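# Kolmogorov machines and pure Lisp cannot simulate Schönhage machines in real time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a binary language that a storage modification machine recognizes in real time, but whose on-line recognition takes Ω(n log n / log log n) steps on every Kolmogorov–Uspensky machine. This settles the question, going back to Schönhage, of whether the two models are real-time equivalent. The same bound holds for pure Lisp, so Pippenger's separation of pure from impure Lisp holds without his assumption of indivisible atomic data. The bounds are on total time, allow bounded-error randomization, and are within a factor O(log log n) of the general simulations. The proof adapts the trace-counting argument that Iacono and Özkan used for decrease-key.

## 1. Introduction

### 1.1 The problems and previous results

A Kolmogorov–Uspensky machine (KUM) [KU58] locally rewrites an undirected graph of bounded degree. Schönhage's storage modification machine (SMM) [Sch80] rewrites a directed graph of bounded out-degree and unbounded in-degree. An SMM simulates a KUM in real time. Schönhage left the converse open; see also [Gur88].

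Grigoriev [Gri76] separated KUMs from Turing machines in real time. Shvachko [Shv91] proposed a language to separate SMMs from KUMs, and proved, under some restrictions, that weaker machines with tree storage cannot recognize it in real time. Petersen [Pet12] then showed that a KUM does recognize that language in real time, and recorded the problem as still open. To my knowledge, no superconstant lower bound on the simulation overhead was known.

A parallel question concerns mutation. Pippenger [Pip97] showed that pure Lisp simulates n steps of impure Lisp in O(n log n) steps, and that Ω(n log n) steps are necessary for an on-line problem. His lower bound requires the inputs to be indivisible atoms from an unbounded supply; see [BA96] on this restriction. I know of no previous superlinear bound over a finite alphabet. Arguments about incompressible items, such as those of [Pip97, BG92], do not apply to bits, which a machine may recode freely.

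### 1.2 The model

A *pointer machine* has a finite control, ρ registers, and a growing set of nodes. Each node has a *record*, consisting of a label from a finite alphabet and d pointer fields. Registers and fields hold a node or nil. In one step the machine can do one of the following:

- create a node, with fields copied from registers, and put it in a register;
- clear or copy a register, or load a field of a node held in a register;
- overwrite the label of a node held in a register, or overwrite one of its fields with the contents of a register;
- branch on the label of a node held in a register, on equality of registers, or on a coin toss;
- read an input bit or write an output bit.

Up to constant factors, the deterministic version is the SMM. It is also impure Lisp over finitely many atoms.

An *on-line recognizer* alternately reads a bit and writes a bit. Each output must say whether the input read so far is in the language. Its time on an input of length n is the number of steps up to the n-th output. It runs in *real time* if it takes O(1) steps per output.

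A machine is **Δ-restricted** if it declares each node at creation to be *frozen* or *mutable*, and obeys two rules:

1. A frozen node is never overwritten and points only to frozen nodes.
2. A mutable node is never the target of more than Δ pointer fields at once.

Frozen nodes may have any in-degree.

A KUM is an O(1)-restricted machine with only mutable nodes: represent each edge by two opposite pointers, and perform each local rewriting in O(1) steps. A pure Lisp program in Pippenger's sense, over finitely many atoms, is a machine with only frozen nodes.

### 1.3 Results

Logarithms are binary.

**Theorem 1.** There is a language PTR ⊆ {0,1}\* with the following properties.

(a) A deterministic pointer machine recognizes PTR in real time.

(b) For every pointer machine 𝒜 there are δ > 0 and n₀ such that the following holds for all n ≥ n₀ and Δ ≥ 2. Suppose that on every input of length n, 𝒜 is Δ-restricted and recognizes PTR on-line, each output being correct with probability at least 2/3. Then its expected time on some input of length n is at least

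$$\delta\,\frac{n\log n}{\log\Delta\cdot\log\log n}.$$

**Corollary 2.**

1. Every KUM needs Ω(n log n / log log n) steps to recognize PTR on-line. Hence KUMs cannot simulate SMMs in real time, or even on-line in linear total time.
2. Every pure Lisp program needs Ω(n log n / log log n) steps to recognize PTR on-line, although an impure program does so in real time.
3. Every pointer machine that recognizes PTR on-line in linear time builds nodes of in-degree $n^{\Omega(1/\log\log n)}$.

For item 3, declare all nodes mutable.

The overhead in items 1 and 2 is optimal up to O(log log n). For pure Lisp this follows from Pippenger's simulation. A KUM can simulate n steps of an SMM in O(n log n) steps by the standard method: number the nodes in binary and keep their records in a binary trie.

### 1.4 Method and credits

Iacono and Özkan [IÖ14], building on Fredman [Fre99], prove their heap lower bound by comparing two quantities. A pointer computation of T steps has only $2^{O(T)}$ traces, while the structure it must handle has much more entropy. They exploit this through sets of distinct histories on which the algorithm behaves identically. They also observe that Fibonacci heaps escape the bound by using nodes of huge in-degree.

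We use the same accounting and make that escape route the hard problem. The input builds a large table of pointers into L = Θ(log n / log log n) small arrays, which are continually rewritten. A query names a row, using O(log n) bits, and asks for the L bits that the row points to. A row has entropy Θ(L log n). We show that the trace of the query reveals a constant fraction of this entropy.

The heap model prescribes how data are stored, whereas our machine may use any encoding. Lemma 3 deals with this. It constructs one small collection of alternative histories that serves all rows. Knowing which alternatives a query cannot distinguish from the true history narrows down where the row points. Lemma 5 shows that, on a restricted machine, the trace identifies those alternatives.

The proof also uses the chronogram method [FS89], cell sampling [PTW10, Lar12], and conditioning on random coordinates [Mon08, RT12]. Cell sampling with one-bit answers has a known difficulty: a decoder cannot tell an unsampled cell from an unmodified one. Larsen, Weinstein and Yu [LWY18] and Ko [Ko26a, Ko26b] address it in the cell-probe model. Our consistency test on alternative histories plays a role similar to Ko's verification round. Cell-probe bounds with logarithmic word size cannot imply Theorem 1, since PTR takes O(1) probes per input bit in that model.

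## 2. The language and the hard inputs

Consider an interpreter with three registers, whose nodes have two pointer fields and a one-bit label. For registers u, v and e ∈ {0,1}, its commands are

> u := new,  u := v,  u := u.e,  u.e := v,  label(u) := e,  report(u).

Registers and new fields start as nil, and new labels start as 0. Encode the commands by bit strings of one fixed length. Unused codes and commands that dereference nil do nothing.

A word is in **PTR** if it is a sequence of complete commands whose last command is report(u), with u holding a node labelled 1. Executing the commands as they arrive proves Theorem 1(a).

From now on we write array bits and reported bits as signs ±1. For a large integer k, put

$$N=2^k,\qquad \beta=2^{\lceil 8\log k\rceil},\qquad L=\Big\lfloor \frac{k}{20\log\beta}\Big\rfloor,\qquad M_i=2^{\lfloor k/20\rfloor}\beta^i\quad(0\le i\le L).$$

Then L = Θ(k / log k), and $4\cdot 2^{k/20}\le M_i\le 2^{k/10}$ for 1 ≤ i ≤ L.

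Choose $S_{j,i}\in[M_i]$ independently and uniformly for j ∈ [N] and i ∈ [L]. The input is assembled from three kinds of command sequences.

**Setup.** Build the following below one root node.

- For each i ∈ [L], build *array i*: a complete binary tree with $M_i$ leaves, with the leaves also chained in a list.
- Build a complete binary tree with N leaves. Leaf j heads a list of L nodes. The spare field of the i-th node points to leaf $S_{j,i}$ of array i.

There are O(NL) nodes, each at depth O(k). Setting every pointer by navigating from the root takes O(NLk) commands.

**Write$_i$(x).** Walk along the leaves of array i and label them with $x\in\{\pm1\}^{M_i}$. This takes $O(M_i)$ commands.

**Query(j).** Walk to leaf j and along its list, reporting entry $S_{j,i}$ of array i for each i. This takes O(k) commands.

The lengths of these sequences do not depend on S, x or j.

A *0-block* consists of $M_0$ queries. For i ≥ 1, an *i-block* consists of one Write$_i$ followed by β successive (i−1)-blocks. All written vectors and query indices are independent and uniform. An i-block contains $M_i$ queries and has length $O((k+i)M_i)=O(kM_i)$.

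The hard input is the setup followed by $kN/M_L$ successive L-blocks. It contains Q = kN queries and has length at most $c_0k^22^k$, for an absolute constant $c_0$. Given n, take the largest k with $c_0k^22^k\le n$ and pad the input to length n. Then

$$k=\Theta(\log n),\qquad Qk=\Theta(n).\tag{1}$$

## 3. A sketch made of alternative histories

This section does not involve pointer machines. Fix M with $2^{k/20}\le M\le 2^{k/10}$, and put

$$t=\Big\lfloor\frac{k}{160\log k}\Big\rfloor .$$

A *storage scheme* assigns two objects to every $x\in\{\pm1\}^M$:

- a *header* π(x) of at most M/k bits;
- a *table* $D_x:[N^2]\to\{0,1\}^{k^3}\cup\{\bot\}$ whose support, the set of addresses with non-blank contents, has size at most $k^4M$.

A *reader* is a deterministic procedure that sees π(x), adaptively probes $D_x$, and outputs y(x) ∈ {−1,0,1}. It makes at most $k^4$ probes, of which at most t are non-blank. Let P(x) be the set of addresses it probes.

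**Lemma 3.** For every storage scheme there is a randomized map from x to a *sketch* σ of at most $2^{k/4}$ bits. The sketch specifies a set B ⊆ [M] and a set of addresses

$$K\subseteq\bigcup_{x'}\operatorname{supp}D_{x'},\qquad |K|\le 2k^{10}2^{k/5}.$$

There is also a decoding rule Λ, depending only on k and M, that maps a sketch and a subset of K to a list of at most √M elements of [M]. For uniform X ∈ {±1}^M and its sketch σ:

1. E|B| = o(M).
2. For every reader and every m ∈ [M],

$$\Pr\big[m\in B\cup\Lambda(\sigma,P(X)\cap K)\big]\ \ge\ \big(\mathbb E[y(X)X_m]\big)^2-\tfrac1{50}-o(1).$$

The sketch does not depend on the reader. The o(·) terms are as k → ∞, uniformly over M, schemes, readers and m.

**Proof.** Put $p=k^{-8}$, θ = 1/200 and J = ⌈M/k⌉. A random *window* ω consists of three independent choices:

- a set C containing each address independently with probability p;
- a uniform integer h ∈ {0,…,J−1};
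- independent uniform coordinates $m_1,\dots,m_J\in[M]$.

The observation of x through ω is

$$W_\omega(x)=\big(\pi(x),\ D_x|_C,\ x_{m_1},\dots,x_{m_h}\big).$$

Fix a reader and let Z(x) be its sequence of probe results. Define two vectors in $[-1,1]^M$:

$$a(x)=\mathbb E_\omega\,\mathbb E\big[X\mid W_\omega(X)=W_\omega(x)\big],$$

$$b(x)=\mathbb E_\omega\,\mathbb E\big[X\mid W_\omega(X)=W_\omega(x),\ Z(X)=Z(x)\big].$$

Only b depends on the reader.

**Step 1: three estimates.** Write H for entropy and 𝐈 for mutual information. For a sign-valued Y, Pinsker's inequality gives

$$\mathbb E\big(\mathbb E[Y\mid W,Z]-\mathbb E[Y\mid W]\big)^2\le 2\,\mathbf I(Y;Z\mid W).\tag{2}$$

Given C, we can describe $D_x|_C$ by listing its non-blank entries. On average there are at most $pk^4M$ of them, each taking $O(k^3)$ bits. Hence $\mathbb E_\omega H(W_\omega(X))=O(M/k)$.

The coordinates of X are independent, so $\sum_m \mathbf I(X_m;W_\omega)\le H(W_\omega)$ for each ω. Applying (2) with trivial conditioning, and Jensen's inequality over ω, gives

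$$\mathbb E\|a(X)\|_2^2=O(M/k).\tag{3}$$

Next, $H(Z)=O(k^7)$. For fixed C and $m_1,\dots,m_J$, the chain rule gives

$$\sum_{h=0}^{J-1}\mathbf I\big(X_{m_{h+1}};Z\mid \pi(X),D_X|_C,X_{m_1},\dots,X_{m_h}\big)\le H(Z).$$

Averaging yields $\mathbb E_\omega\sum_m\mathbf I(X_m;Z\mid W_\omega)\le (M/J)H(Z)$. By (2) and Jensen's inequality,

$$\mathbb E\|b(X)-a(X)\|_2^2=O(k^8).\tag{4}$$

Finally, y is a function of the header and Z, and |y| ≤ 1. By Cauchy–Schwarz,

$$\mathbb E[X_mb_m(X)]=\mathbb E_\omega\,\mathbb E\Big[\big(\mathbb E[X_m\mid W_\omega,Z]\big)^2\Big]\ge\big(\mathbb E[y(X)X_m]\big)^2.\tag{5}$$

**Step 2: the sketch.** Put $R=k^3p^{-t}$, so that $R\le k^32^{k/20}$. Draw R independent windows. For each drawn window ω, draw R independent *alternatives* uniformly from

$$\{x':W_\omega(x')=W_\omega(x)\}.$$

The sketch stores:

- the set $B=\{m:|a_m(x)|>\theta\}$ and the table $D_x$;
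- for each window, the set $C\cap\operatorname{supp}D_x$;
- every alternative x′, together with its table $D_{x'}$.

Let K be the union of the supports of the stored tables. Then $|K|\le(R^2+1)k^4M\le2k^{10}2^{k/5}$. The sketch has $O(R^2k^7M)$ bits, which is at most $2^{k/4}$ for large k. Item 1 follows from (3).

**Step 3: the decoder.** Write P = P(x) and $I=I(x)=P\cap\operatorname{supp}D_x$, so that |I| ≤ t.

Call a window *suitable* if I ⊆ C. Call an alternative x′ *indistinguishable* if $D_{x'}$ and $D_x$ agree on P. Since the two headers are equal, this is equivalent to Z(x′) = Z(x). The decoder can test both properties from σ and P ∩ K, because all stored tables are blank outside K.

The decoder takes the first $k^2$ suitable windows and, in each, the first indistinguishable alternative. Let $\tilde b$ be the mean of these $k^2$ vectors. It returns

$$\{m\notin B:|\tilde b_m|\ge3\theta\}.\tag{6}$$

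If it runs out of windows or alternatives, or if this set has more than √M elements, it returns the empty list.

**Step 4: the estimate is accurate.** For the analysis, extend the sequence of windows and each sequence of alternatives indefinitely.

Given x, a suitable window is distributed as an unconditioned window ω with C replaced by C ∪ I. Equal headers and equal values of Z already force the tables to agree on I. So the alternative selected in this window is uniform on

$$\{x':W_\omega(x')=W_\omega(x),\ Z(x')=Z(x)\}.$$

Thus, given x, the selected vectors are independent and have mean b(x). By Hoeffding's inequality,

$$\Pr\big[\|\tilde b-b(x)\|_\infty>\theta\big]\le 2Me^{-k^2\theta^2/2}=o(1).$$

**Step 5: the finite sequences suffice.** A window is suitable with probability at least $p^t$. The expected index of the $k^2$-th suitable window is therefore at most $k^2p^{-t}=R/k$. It exceeds R with probability at most 1/k.

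Given x and ω, the expected index of the first indistinguishable alternative is

$$\lambda(x,\omega)=\frac{|\{x':W_\omega(x')=W_\omega(x)\}|}{|\{x':W_\omega(x')=W_\omega(x),\ Z(x')=Z(x)\}|}.$$

Fix ω. Suppose x and x′ have the same observation, and both I(x) and I(x′) lie in C. Then Z(x) = Z(x′), by induction on the probes: a probe inside C has equal results, and a probe outside C is blank in both tables.

So within a fiber of $W_\omega$, all x with I(x) ⊆ C lie in a single class of Z. The sum of λ over that class equals the size of the fiber. Summing over the fibers gives

$$\mathbb E_X\big[\mathbf 1\{I(X)\subseteq C\}\,\lambda(X,\omega)\big]\le1.$$

The expected waiting time in a suitable window is therefore

$$\mathbb E_X\Big[p^{-|I(X)|}\,\mathbb E_\omega\big[\mathbf 1\{I(X)\subseteq C\}\,\lambda(X,\omega)\big]\Big]\le p^{-t}.$$

By Markov's inequality and a union bound, some of the $k^2$ waiting times exceeds R with probability at most $k^2p^{-t}/R=1/k$.

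**Step 6: conclusion.** By Steps 4 and 5 and by (4), the following all hold with probability 1 − o(1):

- the decoder does not run out of windows or alternatives;
- $\|\tilde b-b\|_\infty\le\theta$;
- $\|b-a\|_2^2\le\theta^2\sqrt M$.

In that case every m in (6) has $|b_m-a_m|\ge\theta$, so (6) has at most √M elements. Moreover, every m with $|b_m|\ge4\theta$ lies in B or in (6). By (5),

$$\big(\mathbb E[y(X)X_m]\big)^2\le\mathbb E|b_m|\le4\theta+\Pr[|b_m|\ge4\theta].$$

Since 4θ = 1/50, item 2 follows. ∎

## 4. Traces of restricted machines

Fix a machine 𝒜 as in Theorem 1(b), and put c = max(Δ, d) + 1. Suppose, for a contradiction, that its expected time on the hard input is at most QT, where

$$T=\frac{\varepsilon kL}{\log c}\le k^2.\tag{7}$$

Here ε > 0 is a small constant to be chosen. From now on, implicit constants and o(1) terms may depend on 𝒜, but not on Δ or ε.

We give the machine a separate sequence of coins for each input position. This does not change its behaviour in distribution.

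### 4.1 A random snapshot

Choose one of the Q query positions uniformly and call it τ. Let Γ be the configuration just after the last output preceding this query. The *current i-block* is the i-block containing τ.

For j ∈ [N], *run j* is the computation from Γ on Query(j), using the coins of these input positions. Let $T_j$ be its number of steps. The actual query index at τ is uniform and independent of the earlier input and of the coins. Hence

$$\frac1N\sum_j\mathbb E\,T_j\le T.\tag{8}$$

Let $U_i$ be the set of nodes created or overwritten between the start of the current i-block and Γ. Then $U_0\subseteq\dots\subseteq U_L$. The current i-block is uniform among $Q/M_i$ disjoint blocks, so $\mathbb E|U_i|\le M_iT\le k^2M_i$.

Call Γ *good* if it has at most $N^2$ nodes and $|U_i|\le k^3M_i$ for all i. By Markov's inequality,

$$\Pr[\Gamma\text{ is not good}]\le k^3/N+(L+1)/k=o(1).\tag{9}$$

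Name the nodes by their order of creation. In a good configuration, names lie in $[N^2]$ and records have O(k) bits.

### 4.2 Few nodes lead to recent changes

For a set K of nodes of Γ, let $\operatorname{pred}_r(K)$ be the set of nodes from which K can be reached along fewer than r pointers. It includes K.

**Lemma 4.** If $K\supseteq U_i$ and every node of $K\setminus U_i$ is mutable, then $|\operatorname{pred}_r(K)|\le c^{r-1}|K|$.

**Proof.** A frozen node of K lies in $U_i$, so it was created in the current i-block. Any node pointing to it was created or overwritten afterwards, and so already lies in $U_i$. A mutable node has at most Δ predecessors, all of them mutable.

Thus $\operatorname{pred}_2(K)$ has at most c|K| nodes and again satisfies the hypothesis. Iterate. ∎

### 4.3 Describing where a query went

A node of Γ is *visited* by run j if it is in a register at some time during that run. The initial register contents are *roots*.

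Any other visited node v first enters a register by a load from a field of some node u. That field was not written or initialized during the run, since its value would then have come from a register. So u is a visited node of Γ, and the pointer from u to v is present in Γ. Make u the parent of v.

This defines a forest $F_j$ in Γ with at most ρ roots and at most $T_j$ other nodes.

For 0 ≤ z < r, the *(r,z)-anchors* of $F_j$ are its roots and its nodes of depth congruent to z modulo r. Every node of $F_j$ lies fewer than r levels below an anchor, possibly itself. Averaged over z, there are at most $\rho+T_j/r$ anchors.

Put $s=1+\lfloor\log k/\log c\rfloor$, so that

$$c^{s-1}\le k,\qquad s\ge\log k/\log c.\tag{10}$$

Choose an offset z ∈ {0,…,s−1} uniformly and independently. Let $A_j$ be the set of (s,z)-anchors of $F_j$.

**Lemma 5.** Let Γ be good. Let $K\supseteq U_L$ be a set of at most $2^{k/4}$ nodes, with every node of $K\setminus U_L$ mutable. There is one string of at most $2^{k/2}$ bits such that, given this string, each set of names $A_j\cap K$ has a self-delimiting description of $O(T_j\log c+k)$ bits.

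**Proof.** Put $r=1+\lfloor k/(10\log c)\rfloor$ and $K^+=\operatorname{pred}_r(K)$. By Lemma 4, $|K^+|\le2^{k/10+k/4}$. The shared string lists the names and records of the nodes in $K^+$ and marks those in K. For large k it has at most $2^{k/2}$ bits.

For run j, choose z′ so that there are at most $\rho+T_j/r$ (r,z′)-anchors. The description has two parts:

- The shape of $F_j$, including the field used by each edge, with marks on the nodes of $A_j$ and on the (r,z′)-anchors that lie in $K^+$. This takes $O(T_j+1)$ bits.
- The names of the (r,z′)-anchors that lie in $K^+$. This takes at most $2k(\rho+T_j/r)=O(k+T_j\log c)$ bits.

Whenever the decoder knows the name of a forest node in $K^+$, it reads the names of that node's children from the shared string.

A forest node v ∈ K lies fewer than r levels below an (r,z′)-anchor. That anchor and the whole path down to v lie in $K^+$. So the decoder names every forest node in K, and the marks identify $A_j\cap K$. ∎

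## 5. Proof of Theorem 1(b)

### 5.1 One storage scheme per array

Put $V_i=\operatorname{pred}_s(U_i)$. These sets are nested. If Γ is good, Lemma 4 and (10) give $|V_i|\le k^4M_i$.

Let ball(v) list the names and records of all nodes reachable from v along fewer than s pointers. It has at most $c^{s-1}\le k$ nodes. In a good configuration it takes $O(k^2)$ bits.

Fix i ∈ [L]. Let x be the vector written at the start of the current i-block. This is the content of array i at position τ.

The *context* consists of τ, z, all the coins, and all random choices in the input other than x. In particular it includes S. Given the context:

- x is uniform;
- the configuration Γ⁻ at the start of the current i-block is fixed;
- Γ and the sets $U_\bullet$, $V_\bullet$ and $A_j$ are functions of x.

For each context, define a storage scheme with $M=M_i$. If Γ(x) is not good, the header is a special symbol and the table is blank. Otherwise:

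- π(x) contains the control state, the registers, and the pairs (v, ball(v)) for $v\in V_{i-1}$;
- $D_x(v)$ is ball(v), padded to $k^3$ bits, if $v\in V_i\setminus V_{i-1}$, and is ⊥ otherwise.

The header has $O(k^6M_{i-1})=O(M_i/k^2)$ bits, and the support has size at most $k^4M_i$. So this is a valid storage scheme for large k.

*Reader j* simulates run j, with the context built in. When it first reaches an anchor $v\in A_j$, it probes address v. It then knows ball(v), by one of three cases:

- If $v\in V_{i-1}$, the header contains it.
- If $v\in V_i\setminus V_{i-1}$, the probe returns it.
- Otherwise no node of ball(v) is in $U_i$, so the ball is the same as in Γ⁻.

Every visited node lies in the ball of an anchor reached no later than itself. So the reader always has the records it needs. It keeps track of the run's own writes and new nodes directly.

The reader *gives up* and outputs 0 if the header is the special symbol, if it makes its t-th non-blank probe, or if the run exceeds $k^3$ steps. Otherwise it outputs the machine's answer to the i-th report of the query. It is thus a valid reader. When it does not give up, its probe set is exactly $A_j$.

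Let η be the probability of giving up, averaged over i and j. The sets $V_i\setminus V_{i-1}$ are disjoint, so each anchor is non-blank for at most one i. By (7)–(10) and Markov's inequality,

$$\eta\le o(1)+\frac{\rho+T/s}{Lt}\le o(1)+\frac{\varepsilon k}{t\log k}\le o(1)+161\,\varepsilon .$$

Take ε ≤ 1/20000. Then η ≤ 1/100 for large k.

### 5.2 The traces locate many table entries

For each i, apply Lemma 3 to the scheme just defined. This gives a sketch $\sigma_i$ with sets $B_i$ and $K_i$. Call (j,i) a *hit* if Γ is good and

$$S_{j,i}\in\Lambda(\sigma_i,A_j\cap K_i).$$

**Claim 6.** For large k, the expected number of hits is at least NL/20.

**Proof.** Fix i, j and a context. Then $m=S_{j,i}$ is fixed. Let $\gamma=\mathbb E_x[y(x)x_m]$ for reader j.

The machine's answer equals $x_m$ with overall probability at least 2/3. So the average of γ over i, j and contexts is at least 1/3 − η.

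Apply Lemma 3(2) and Jensen's inequality, and discard the cases in which the reader gives up. Averaged over i and j, the probability that (j,i) is a hit or that $S_{j,i}\in B_i$ is at least

$$(1/3-\eta)^2-\tfrac1{50}-\eta-o(1)\ \ge\ \tfrac1{15}.$$

It remains to bound the second event. Since $N/M_i\ge2^{9k/10}$, Chernoff's bound shows that, with probability 1 − o(1), no value occurs more than $2N/M_i$ times in column i of S. In that case at most $2N|B_i|/M_i$ rows have $S_{j,i}\in B_i$, however $B_i$ depends on S. By Lemma 3(1), the average probability that $S_{j,i}\in B_i$ is o(1). The claim follows. ∎

When Γ is good, let K consist of $U_L$ and all nodes of Γ whose names lie in some $K_i$.

**Claim 7.** K satisfies the hypotheses of Lemma 5.

**Proof.** For large k,

$$|K|\le k^3M_L+2Lk^{10}2^{k/5}\le2^{k/4}.$$

Suppose a frozen node $v\notin U_L$ has its name in $K_i$. Since $v\notin U_i$, it already exists in the configuration Γ⁻ for array i. Every node reachable from v in Γ⁻ is frozen. None of these nodes is created or overwritten in the current i-block, whichever vector x′ is written.

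Hence $v\notin V_i(x')$ for every x′, and v is in the support of no table $D_{x'}$. This contradicts $v\in K_i$. ∎

### 5.3 Compressing the table

The table S has entropy $H(S)=N\sum_{i=1}^L\log M_i$. We give it a randomized prefix-free encoding. The encoder knows the whole experiment. The decoder knows only 𝒜, k and Δ.

The first bit says whether Γ is good. If it is not, write S directly in H(S) bits. If it is, write:

1. the sketches $\sigma_1,\dots,\sigma_L$ and the shared string of Lemma 5, padded to fixed lengths;
2. for each j, the description of $A_j\cap K$ from Lemma 5;
3. for each (j,i), one bit saying whether it is a hit;
4. for each hit, the position of $S_{j,i}$ in its list, in $\lceil\frac12\log M_i\rceil$ bits, and for each other pair, $S_{j,i}$ itself, in $\log M_i$ bits.

From items 1 and 2 the decoder obtains every set $A_j\cap K_i$, and hence every list. It therefore always recovers S.

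Item 1 takes o(N) bits. By (7) and (8), item 2 takes $O(N(T\log c+k))=O(\varepsilon NkL+Nk)$ bits in expectation. Item 3 takes NL bits. In item 4, each hit saves at least k/40 bits.

By Claim 6, the expected length of the encoding is at most

$$H(S)+NkL\Big(O(\varepsilon)+o(1)-\frac1{800}\Big).$$

For a sufficiently small ε, depending only on 𝒜, and all large k, this is less than H(S). That is impossible. The expected length of a prefix-free codeword is at least its entropy, and this codeword determines S.

Hence the expected time on the hard input exceeds QT. By (1), and since log c = O(log Δ),

$$QT=\frac{\varepsilon\,Qk\,L}{\log c}=\Omega\!\left(\frac{n\log n}{\log\Delta\cdot\log\log n}\right).$$

Some input of length n has at least this expected time. This proves Theorem 1. ∎

## 6. What remains open

For both KUMs and pure Lisp, the worst-case overhead of simulating SMMs on-line on binary inputs now lies between Ω(log n / log log n) and O(log n). The remaining factor arises because successive arrays must differ in size by a polylogarithmic factor.

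The theorem does not address off-line computation, in which all outputs may be postponed. It also does not cover lazy evaluation, which overwrites shared nodes and is known to evade Pippenger's lower bound [BJM97].
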